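\documentclass[oneside,12pt,reqno]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\TT}{\mathbb T}
\newcommand{\KK}{\mathbb K}
\newcommand{\EE}{\mathbb E}
\newcommand{\zd}{\mathbb Z^d}
\newcommand{\m}{\mathbf m}
\newcommand{\n}{\mathbf n}
\newcommand{\be}{\mathbf e}
\newcommand{\bu}{\mathbf u}
\newcommand{\bc}{\mathbf c}
\newcommand{\bg}{\mathbf g}
\newcommand{\p}{\mathfrak p}
\newcommand{\Log}{\operatorname{Log}}
\newcommand{\tor}{\mathrm{tor}}

\begin{document}
\allowdisplaybreaks
\frenchspacing

\title[Disjointness on connected groups]{Disjointness and measure rigidity
for algebraic actions on connected groups}
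\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine when algebraic $\zd$-actions on compact connected abelian
groups of arbitrary dimension are mutually disjoint. The only obstruction
is a common factor for a subaction of finite index. This follows from a
positive entropy measure rigidity theorem that holds in every entropy rank
below $d$ and needs no irreducibility. The proof splits entropy along a
possibly continuous family of Lyapunov directions and solves a filtering
problem in each direction.
\end{abstract}

\maketitle

Einsiedler and Ward~\cite{ew} used entropy geometry to prove disjointness
for many algebraic $\zd$-actions on zero-dimensional groups. They set as a
goal the extension to general algebraic actions of what is known about
joinings of commuting toral automorphisms. We carry this out for
disjointness on connected groups, where the groups are typically
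infinite-dimensional and every non-trivial element of the action may have
infinite entropy. There are two main results.

\medskip
\noindent{\bf Theorem~\ref{disjoint}.}
{\it Algebraic $\zd$-actions $\mathsf X_1,\dots,\mathsf X_n$ on compact
connected abelian groups are mutually disjoint if and only if no two of
them have a non-trivial common measurable factor after restriction to a
subgroup of finite index.}
\medskip

No mixing, expansiveness or finiteness is assumed, and the full statement
gives an equivalent condition on the associated primes of the dual
modules. The criterion separates systems that entropy cannot tell apart;
see Example~\ref{twins}.

In the second result $G_\mu$ is the group of translations that preserve
$\mu$. The set $Z(M)$, defined in Section~\ref{introduction}, is finite
unless a top-dimensional component of the variety of $M$ is invariant under
a non-trivial subtorus. When it is finite, it determines an integer $q_0$.

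\medskip
\noindent{\bf Theorem~\ref{main}.}
{\it Let $\mathsf X_M$ be a mixing algebraic $\zd$-action on a connected
group, with $M$ Noetherian and entropy rank at most $k<d$. Let $\mu$ be an
invariant measure, and assume that either
\begin{enumerate}
\item[(a)] $\mu$ is ergodic for every subgroup of rank $d-k+1$, or
\item[(b)] $Z(M)$ is finite and $\mu$ is ergodic for $q_0\zd$.
\end{enumerate}
Then every subgroup of rank $k$ acts on $(X_M/G_\mu,\mu)$ with zero
entropy.}
\medskip

A joining is a measure on a product, so it is essential here that $M$ may
be reducible. Example~\ref{sharp} shows that ergodicity of the subgroups
of finite index is not enough when $Z(M)$ is infinite. A further
consequence, Theorem~\ref{factors}, describes all measurable factors of a
large class of these actions.

The case $k=1$ is the theory of tori and solenoids. After work of
Rudolph~\cite{rudolph}, Johnson~\cite{johnson}, Katok and
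Spatzier~\cite{ks}, and Kalinin and Katok~\cite{kk}, it was proved by
Einsiedler and Lindenstrauss~\cite{el}. They also described disjointness
and factors for actions on solenoids without virtually cyclic factors. For
$k=2$ the closest result is in~\cite{ew2}. It treats $\ZZ^3$-actions
satisfying one expanding and one triangular relation, measures for which
every non-trivial element is ergodic, and one particular subgroup of rank
two. Bhattacharya~\cite{bh} proved that factor maps between mixing prime
actions of zero entropy are affine, which deals with the joinings carried
by graphs. For zero-dimensional groups see~\cite{e05} and~\cite{ew}.

The new difficulty for $k>1$ is that the Lyapunov directions may form a
continuum, so that no single half-space carries entropy. We replace
conditional measures on leaves by noisy observations. A non-zero Fourier
coefficient of $\mu$ allows noise in a narrow range of directions to be
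filtered out, and noise that can be filtered out accounts for no entropy.
Filtering appears alongside disjointness in Furstenberg's paper~\cite{fu},
and Fourier coefficients are played against entropy in Host's
proof~\cite{host} of Rudolph's theorem. The polygon in
Section~\ref{redstep} comes from entropy geometry
(\cite{milnor}, \cite{e05}, \cite{ew}). Recurrence along isometric
directions, used in Section~\ref{rigidity}, comes from~\cite{ks}.

We say nothing about measures for which all subgroups of rank $k$ have zero
entropy, a problem that contains Furstenberg's $\times2,\times3$
conjecture. Section~\ref{examples} explains the method in one example and
may be read first.

\section{Introduction}\label{introduction}

Let $R_d=\ZZ[u_1^{\pm1},\dots,u_d^{\pm1}]$. A countable $R_d$-module $M$
defines an algebraic action $\mathsf X_M=(X_M,\alpha)$, where
$X_M=\operatorname{Hom}(M,\TT)$, $\TT=\RR/\ZZ$, and
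$(\alpha^\n x)(b)=x(\bu^\n b)$. Put $\chi_b(x)=e^{2\pi ix(b)}$, and write
$\|\cdot\|$ for the distance to $0$ in $\TT$. For a subgroup
$\Lambda\subset\zd$ let $\alpha_\Lambda$ be the subaction and
$R_\Lambda=\ZZ[\bu^\n\mid\n\in\Lambda]$. Systems are mutually disjoint if
the product of their Haar measures is their only joining.

The group $X_M$ is connected exactly when $M$ is torsion-free over $\ZZ$.
The action is mixing exactly when no $\bu^\n-1$ with $\n\ne0$ lies in an
associated prime. For Noetherian torsion-free $M\neq0$, let
$V=V(M)\subset(\CC^*)^d$ be the zero set of its annihilator. The Krull
dimension is then $\dim M=\dim V+1$, and for mixing actions of zero entropy
this is the entropy rank~\cite{elmw}. When $\dim M\le k$, set
\[
 Z(M)=\{1\}\cup\{\zeta\in\mathbb S^d\mid \zeta V_i=V_j\mbox{ for some }i,j\},
\]
where $\mathbb S^d$ is the unit torus and the $V_i$ are the irreducible
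components of $V$ of dimension $k-1$. This is a finite union of cosets of
subtori of dimension at most $k-1$. If it is finite, let $q_0$ be the order
of the torsion subgroup of the group it generates.

We use the following facts about a subgroup $\Lambda\ne0$.
\begin{itemize}
\item (\cite{lsw}, \cite{schmidt}) The action dual to an
$R_\Lambda$-module has zero entropy if no associated prime is principal. It
has finite entropy if the module is Noetherian and is killed by a non-zero
polynomial. It has completely positive entropy if it is mixing and every
associated prime is principal. In particular, $\alpha_\Lambda$ has zero
entropy on $X_M$ if $\dim M<\operatorname{rank}\Lambda$.
\item (\cite{kl}, \cite{gtw}) In a measure-preserving $\Lambda$-action,
functions orthogonal to the Pinsker algebra have absolutely continuous
spectral measures. Actions of completely positive entropy are disjoint from
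actions of zero entropy.
\end{itemize}

Let a free abelian group $\Gamma$ of finite rank, possibly zero, act on a
standard probability space. A \emph{process} is an equivariant random
variable, and is identified with the invariant $\sigma$-algebra it
generates. A random vector or a partition stands for the process of its
translates. Write $h_\Gamma(A\mid C)$ for conditional dynamical entropy. If
$L$ is a submodule of an $R_\Gamma$-module $L'$ and $y$ is a process in
$X_{L'}$, then
\begin{equation}\label{fibre}
 h_\Gamma\bigl(y\bigm|y|_L\bigr)\le h_{\mathrm{top}}(X_{L'/L}).
\end{equation}
Indeed, if $y'$ is a conditionally independent copy of $y$ over $y|_L$, the
left-hand side is $h_\Gamma(y-y'\mid y')$, and $y-y'\in X_{L'/L}$.

The \emph{information rate} is
\[
 I(A;B\mid C)=\sup_\xi\bigl(h_\Gamma(\xi\mid C)-h_\Gamma(\xi\mid B,C)\bigr),
\]
where $\xi$ runs over finite $A$-measurable partitions. Equivalently, it is
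the supremum of $\lim_F|F|^{-1}I(\xi^F;\eta^F\mid C)$ over finite
partitions $\xi$ of $A$ and $\eta$ of $B$, the limit being taken along
cubes. So it is symmetric, is monotone in $A$ and $B$, is at most
$h_\Gamma(A\mid C)$, obeys the chain rule, and vanishes under conditional
independence.

Suppose that processes $y_i$ converge in probability to $y$ in a compact
metric space. Using partitions with null boundary, one sees that
\begin{equation}\label{usc}
 \limsup_i h_\Gamma(\xi\mid y_i,C)\le h_\Gamma(\xi\mid y,C)
\end{equation}
for finite $\xi$. If $I(A;B)<\infty$ and $B$ is conditionally independent
of $(y_i,y,C)$ given $A$, then $I(A;B\mid y_i,C)=I(A;B)-I(B;y_i,C)$, and
therefore
\begin{equation}\label{usc2}
 \limsup_i I(A;B\mid y_i,C)\le I(A;B\mid y,C).
\end{equation}

A \emph{multiplier} is a bounded Borel matrix function on
$\widehat\Gamma$. It acts on square-integrable random vectors by the
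spectral theorem. We write $\bg$ for standard Gaussian white noise in
$\RR^r$. If $\bg$ is independent of $(v,C)$, then
\begin{equation}\label{gauss}
 I(v,C;v+\bg)\le\tfrac12\EE|v|^2,\qquad
 I(v,C;v+\bg)\le\tfrac12\int\log\det(1+S_v),
\end{equation}
the second when $v$ has a bounded spectral density $S_v$. Also
$I(v;v+w)<\infty$ if $v\in L^2$ and $w$ is an independent Gaussian process
whose spectral density is bounded and has integrable $\log\det$. These
statements follow from the Gaussian bound for differential entropy on
cubes~\cite{ct} and Szeg\H o's limit theorem.

\section{Entropy geometry on connected groups}\label{geometry}

In Sections~\ref{geometry} and~\ref{redstep}--\ref{rigidity}, the module
$M$ is Noetherian, torsion-free and mixing, with $\dim M\le k<d$, and
$X=X_M$. We fix an invariant measure $\mu$, a random point $x$ with law
$\mu$, and a subgroup $\Lambda$ of rank $k\ge1$. The Pinsker algebra $\Pi$
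of $(\mu,\alpha_\Lambda)$ is invariant under $\zd$. Since $k<d$ we may fix
a subgroup $\Sigma=\Lambda\oplus\ZZ\m'$ of rank $k+1$. Put
$\Sigma^*=\operatorname{Hom}(\Sigma,\RR)$.

\subsection{A generic subgroup of rank $k-1$}
As $\dim V<k$, some primitive non-zero $f\in R_\Lambda$ kills $M$. Some
non-zero $f^*\in R_\Sigma$ with coefficients in $\{0,\pm1\}$ also kills
$M$. To see this, note that the image of $R_\Sigma\otimes\QQ$ in
$\operatorname{End}(M\otimes\QQ)$ is a finite module over a polynomial ring
in at most $k-1$ variables. The monomials in a cube of side $a$ are thus
represented by vectors of polynomials of degree $O(a)$, with a common
denominator and numerators of size $e^{O(a)}$. Their $2^{a^{k+1}}$ subset
sums take only $e^{O(a^k)}$ values, so two of them agree.

Let $W$ be a component of dimension $k-1$ of the Zariski closure of the
image of $V$ in $\operatorname{Hom}(\Sigma,\CC^*)$. Define
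$\Log:W\to\Sigma^*$ by $(\Log z)(\n)=\log|z^\n|$. Call $W$ \emph{flat} if
all of $\Log W$ vanishes on some non-zero $\be_W\in\Sigma\otimes\RR$. Call
an open ray in $\Sigma^*$ \emph{exceptional} for $W$ if its preimage
contains a totally real $(k-1)$-dimensional submanifold of the smooth locus
of $W$. We use dimension theory for sets definable in the real exponential
field (\cite{wilkie}, \cite{vdd}).

\begin{lemma}\label{exceptional}
If $W$ is not flat, its exceptional rays lie in a definable set of rays of
dimension at most $k-2$.
\end{lemma}

\begin{proof}
A point is flat, so $k\ge2$. Put $h=\Log$ and $\pi=h/|h|$. Let $W^\sharp$
be the definable set of smooth points at which $h\ne0$ and $\ker d\pi$
spans the tangent space over $\CC$. The preimage of an exceptional ray
meets $W^\sharp$ in dimension at least $k-1$. If $W^\sharp$ has empty
interior, its dimension is at most $2k-3$, and the lemma follows.

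Otherwise $W^\sharp$ contains a holomorphic chart on which $\pi$ has
constant rank, necessarily at most $k-1$. The space
$\mathcal T_z=\RR h(z)+\operatorname{im}dh_z$ is tangent to the cone over
the image of $\pi$. It has dimension at most $k$ and is locally constant
along the fibres of $\pi$. Hence $d^2h(Y,Y')\in\mathcal T_z$ for
$Y\in\ker d\pi$ and all $Y'$. As $h$ is locally the real part of a
holomorphic map, $d^2h(iY,Y')=d^2h(Y,iY')$. So all second derivatives of
$h$ lie in $\mathcal T_z$, and $\mathcal T_z$ is constant. By analytic
continuation $W$ is flat.
\end{proof}

Let $\mathcal E$ be the finite set consisting of one vector $\be_W$ for
each flat $W$ and of the non-zero differences of exponents of $f^*$. Choose
a surjection $\ell:\Lambda\to\ZZ$ such that
\begin{enumerate}
\item[(i)] $\ell$ is injective on the support of $f$;
\item[(ii)] no extension of $\ell$ in $\Sigma^*$ lies on an exceptional ray
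of a non-flat $W$;
\item[(iii)] no extension of $\ell$ in $\Sigma^*$ kills two independent
elements of $\mathcal E$.
\end{enumerate}
Each condition excludes a nowhere dense set of directions, so this is
possible. Put $\Gamma=\ker\ell$, choose $\m\in\Lambda$ with $\ell(\m)=1$,
and let $t=\bu^\m$. Write $\kappa_\sigma$ for the extension of $\ell$ with
$\kappa_\sigma(\m')=\sigma$. From now on all information rates are taken
along $\Gamma$.

Let $\KK$ be the field of fractions of $R_\Gamma$. Since $\dim V\le k-1$,
the space $U=\KK\otimes_{R_\Gamma}M$ has finite dimension $r$. Given a
basis $\bc=(c_1,\dots,c_r)$, write $\hat b\in\KK^r$ for the row of
coordinates of $b\in M$, and define matrices $A_\n$ by
$\widehat{\bu^\n b}=\hat bA_\n$. Put $T=A_\m$.

By (i), the extreme coefficients of $f$ as a polynomial in $t$ are units of
$R_\Gamma\otimes\QQ$. By the rational canonical form and Gauss's lemma, we
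can choose the basis and an integer $q\ge1$ so that $qT^{\pm1}$ have
entries in $R_\Gamma$. After scaling the basis, we have $c_l\in M$ and the
relations $qt\bc=(qT)\bc$ hold in $M$.

Let $M'=\sum R_\Lambda c_l$, and let $M_\tor$ be the kernel of $M\to U$.
Each element of $M_\tor$ or of $M/M'$ is killed by $f$ and by a non-zero
element of $R_\Gamma$, and these two polynomials are coprime. Therefore
\begin{equation}\label{negligible}
 \alpha_\Lambda\mbox{ has zero topological entropy on }X_{M_\tor}
 \mbox{ and on }X_{M/M'}.
\end{equation}
In particular $x|_{M_\tor}$ is $\Pi$-measurable, and we may assume
$r\ge1$.

\subsection{Modes and places}
Off the zero set in $\widehat\Gamma$ of some non-zero $g_0\in R_\Gamma$,
all the rational functions $\hat b$ and $A_\n$ are defined, and the joint
eigenvalues and spectral projections of the $A_\n(\theta)$ are locally
analytic. Throughout, $\Theta$ is a compact subset of $\{g_0\ne0\}$
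invariant under conjugation.

A \emph{mode} over $\theta$ is such a joint eigenvalue $\n\mapsto z^\n$.
It satisfies $z\in V$ and $z|_\Gamma=\theta$. Let $E_z\subset\CC^r$ be its
generalized eigenspace of columns. A set $\mathcal M$ of modes has measure
\[
 |\mathcal M|=\int_{\widehat\Gamma}\#\{z\in\mathcal M\mbox{ over }\theta\}\,d\theta .
\]
A mode is \emph{unstable} if $|z^\m|>1$. In that case $\Log z$ is a
positive multiple of some $\kappa_\sigma$, and $\sigma$ is its
\emph{slope}.

For a prime $p\mid q$, let $\KK_p$ be the completion of $\KK$ for the
$p$-adic Gauss norm. Split $U\otimes\KK_p$ according to the absolute values
of the eigenvalues of $\Sigma$. The summands $U_\nu$, for all $p\mid q$,
are indexed by finitely many \emph{places} $\nu$, with exponents
$\kappa^\nu\in\Sigma^*$ vanishing on $\Gamma$. Unipotent groups of
matrices generated by finitely many commuting elements are bounded over
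$\KK_p$. So projection to $U_\nu$ gives an ultrametric seminorm on $M$ with
\[
 |\bu^\n b|_\nu=e^{\kappa^\nu(\n)}|b|_\nu\quad\mbox{for }\n\in\Sigma .
\]
A place is \emph{unstable}, with \emph{slope} $\sigma$, if $\kappa^\nu$ is
a positive multiple of $\kappa_\sigma$.

A slope is \emph{atomic} if it belongs to an unstable place or to a set of
unstable modes of positive measure. The next lemma says that atomic slopes
have isometric directions.

\begin{lemma}\label{atomic}
Let $\sigma$ be atomic and fix $\Theta$. There are a non-zero
$\be\in\Sigma\otimes\RR$, numbers $s_i\to\infty$ and $\n_i\in\Sigma$ with
$\n_i-s_i\be\to0$, such that
\begin{itemize}
\item $z^{\n_i}\to1$ for almost every unstable mode of slope $\sigma$ over
$\Theta$;
\item $|(\bu^{\n_i}-1)b|_\nu\to0$ for all $b\in M$ and all unstable places
$\nu$ of slope $\sigma$.
\end{itemize}
\end{lemma}

\begin{proof}
By (iii), the elements of $\mathcal E$ killed by $\kappa_\sigma$ lie on one
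line. We shall see that there is at least one such element. Let $\be$ span
the line, and take it primitive in $\Sigma$ if the line is rational.

Finitely many local analytic branches cover the modes over $\Theta$, and
almost every mode of slope $\sigma$ lies on a branch of constant slope.
Such a branch projects diffeomorphically onto an open subset of
$\widehat\Gamma$. Its restriction to $\Sigma$ is therefore totally real and
Zariski dense in some $W$. By (ii) this $W$ is flat, so
$\kappa_\sigma(\be_W)=0$. For a local logarithm on $W$, the holomorphic
function $(\log z)(\be)$ is purely imaginary, so it is constant on the
branch. By recurrence of linear flows on tori, choose $s_i\to\infty$ so
that $s_i\be\to0$ modulo $\Sigma$ and $s_i(\log z)(\be)\to0$ modulo
$2\pi i$ on each of these branches. This gives the first assertion. If
$\be\in\Sigma$, we can take $s_i$ to be an integer multiple of $i!$ and
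$\n_i=s_i\be$.

Now let $\nu$ have slope $\sigma$, and let $z$ be a joint eigenvalue of
$\Sigma$ on $U_\nu$. Then $f^*(z)=0$, so at least two terms of $f^*(z)$
have maximal absolute value. The exponents of these terms differ by
elements of $\mathcal E\cap\ker\kappa_\sigma$. Hence $\be\in\Sigma$, and
the residue of $z^\be$ is algebraic over $\mathbb F_p$, so it is a root of
unity. Thus $\bu^{a\be}-1$ is topologically nilpotent on $U_\nu$ for some
$a\ge1$, and $\bu^{s_i\be}\to1$ on $U_\nu$.
\end{proof}

\section{A simple example}\label{examples}

\begin{example}\label{helmet}
Let $M=R_3/(1+u_1+u_2,u_3-2)$, the `space helmet' of~\cite{elmw}. Here
$k=2$ and $Z(M)=\{1\}$. Take $\Gamma=\ZZ\be_1$, $\m=\be_3$ and
$\m'=\be_2$. There is one mode $(\theta,-1-\theta,2)$ over each
$\theta\ne-1$, with slope $\log_2|1+\theta|$, and the $2$-adic place is not
unstable. So no slope is atomic.

Suppose that $\widehat\mu(a)\ne0$. A short interval of slopes corresponds
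to a narrow band of frequencies $\theta$. Let $w\in X$ be small Gaussian
noise in this band. Then
\[
 \chi_a(x+w)\approx\chi_a(x)+2\pi i\,\chi_a(x)w(a).
\]
On a typical narrow band the first term has little energy, while the second
contains a copy of the noise multiplied by $\widehat\mu(a)$. A band-pass
filter therefore nearly recovers $w$ from $x+w$.
Section~\ref{redstep} shows that the entropy of $\mu$ is bounded by the sum
of the errors over all bands.
\end{example}

\begin{example}\label{twins}
Replace $u_3-2$ in Example~\ref{helmet} by $u_3^2+2u_3+10$, or by
$u_3^2+4u_3+10$. It is shown in~\cite{ew2} that the two resulting actions
are not conjugate, although their restrictions to each subgroup of rank two
are. No positive power of $-1\pm3i$ equals a power of $-2\pm i\sqrt6$, so
Theorem~\ref{disjoint} shows that they are disjoint.
\end{example}

\begin{example}\label{sharp}
Let $M=R_3/(u_1-2,u_2-3)$, so that $k=2$, the set $Z(M)$ is a circle, and
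$X=X_0^\ZZ$ for a solenoid $X_0$. Choose the coordinates independently,
each being $0$ or Haar distributed with equal probability. This measure is
ergodic for all subgroups of finite index and has $G_\mu=0$. However,
$\ZZ\be_1+\ZZ\be_3$ acts with entropy $\frac12\log2$.
\end{example}

\section{Reduction step}\label{redstep}

Fix $\epsilon>0$, an integer $N\ge2$, and a set $\Theta$ of measure at
least $1-\epsilon$. A random vector $v$ in $\RR^r$ with spectrum in
$\Theta$ gives real random variables $v(b)=\hat bv$ for $b\in M$. Modulo
$1$ these define a process in $X$, also written $v$, and
$\alpha^\n v=A_\n v$.

A \emph{sector} is a compact interval $J\subset\RR$, possibly a point. Let
$\mathcal M_J$ be the set of modes over $\Theta$ with
$\log|z^\m|\ge\epsilon$ and slope in $J$. Let $P_J(\theta)$ be the
orthogonal projection onto the sum of the spaces $E_z$ with
$z\in\mathcal M_J$ over $\theta$. Put
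\[
 M_J=\{b\in M\mid |b|_\nu\le1\mbox{ for all unstable }\nu\mbox{ with slope in }J\}.
\]

\begin{definition}
A \emph{noise} in the sector $J$ is a process $w=w_\infty+w_{\mathrm f}$ in
$X$, independent of $x$, of the following form. The real part is
$w_\infty=DP_J\bg$, where the multiplier $D$ preserves real vectors and is
boundedly invertible on the range of $P_J$. The part $w_{\mathrm f}$ is
independent of $\bg$ and Haar distributed on $M_J^\perp$. With
$\tilde w_\infty$ an independent copy of $w_\infty$, the \emph{increment}
and the \emph{cost} of $w$ are
\[
 o=\bigl(T^Nw_\infty-\tilde w_\infty,\ w_{\mathrm f}|_{t^NM_J}\bigr),\qquad
 \mathsf c(w)=I(w_\infty,w_{\mathrm f};o\mid x+w,\Pi).
\]
\end{definition}

The module $t^NM_J/M_J$ has a finite filtration whose quotients embed in
the fields of fractions of the rings $R_\Gamma/(p)$. So the second
component of $o$ has finite $\Gamma$-entropy. With~\eqref{gauss} this gives
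$I(w_\infty,w_{\mathrm f};o)<\infty$.

The following inequality plays the part of the entropy formula
of~\cite{e05} and~\cite{ew}.

\begin{theorem}\label{reduction}
Let $J_1<\dots<J_s$ be disjoint sectors. Assume that they contain the
slopes of all unstable places, and the slopes of all unstable modes outside
a set of measure $\epsilon$. If $w^j$ is any noise in $J_j$, then
\[
 h_\mu(\alpha_\Lambda)\le C\epsilon+C\frac{\log N}N+\frac1N\sum_{j=1}^s\mathsf c(w^j),
\]
where $C$ depends only on the matrix $T$.
\end{theorem}

\begin{proof}
Take the $w^j$ independent, and let $o^j$ be their increments.

\emph{The remaining directions.}
For $\theta\in\Theta$, let $P_0(\theta)$ be the orthogonal projection onto
the sum of the $E_z$ with $z\notin\bigcup\mathcal M_{J_j}$. Put $P_0=1$ off
$\Theta$. Choose $\tau>0$, a finitely generated $R_\Lambda$-module $M''$
with $M'\subset M''\subset M$, and a non-zero $g\in R_\Gamma$ with
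$g\hat b\in R_\Gamma[1/q]^r$ for all $b\in M''$. Put
\[
 L_0=\{b\in M''\mid |b|_\nu\le1/\tau\mbox{ for all places }\nu
 \mbox{ that are not unstable}\},
\]
so that $tL_0\subset L_0$. With a new white noise $\bg$, define
$w^0(b)=\tau(g\hat b)P_0\bg$ for $b\in L_0$, and extend $w^0$ to a point of
$X$ uniformly at random. By taking $M''$ large and then $\tau$ small, we
can make $w^0$ as close to $0$ in probability as we wish.

Put $o^0=T^NP_0\bg-P_0\tilde\bg$. The integral of $\sum\log^+|z^\m|$ over
the modes in the range of $P_0$ is at most $C\epsilon$. Triangularizing the
exterior powers of $T$ on that range and using~\eqref{gauss}, we get
\begin{equation}\label{junk}
 I(\bg;o^0)\le\tfrac12\int\log\det(1+T^NP_0T^{*N})\le CN\epsilon+C\log N .
\end{equation}

\emph{The polygon.}
Choose a rational $\beta_j$ strictly between $J_j$ and $J_{j+1}$. Choose
$\n_j\in\Sigma$ so that $\n_{j+1}-\n_j$ is a positive multiple of
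$\m'-\beta_j\m$. For $\sigma\in J_i$ and $j\ne i$ we then have
$\kappa_\sigma(\n_j)<\kappa_\sigma(\n_i)$. After adding a multiple of $\m$
to every $\n_j$, we also have $\kappa_\sigma(\n_i)>0$. For an integer
$\rho$ set
\[
 w=w^0+\sum_{j=1}^s\alpha^{-\rho\n_j}w^j,\qquad y=x+w .
\]
Let $\rho\to\infty$, with $w^0$ tending to $0$ fast enough. Then $w\to0$
and $\alpha^{\rho\n_j}w\to w^j$ in probability.

Fix a finite partition $\xi$ of $X$ with $\mu$-null boundaries.
By~\eqref{usc2} and the invariance of $\mu$ and $\Pi$, we may fix $\rho$
and $w^0$ so that
\begin{equation}\label{vertices}
 \sum_{j=1}^sI(w^j_\infty,w^j_{\mathrm f};o^j\mid y,\Pi)\le1+\sum_{j=1}^s\mathsf c(w^j),
 \qquad H\Bigl(\bigvee_{i=0}^{N-1}\alpha^{-i\m}\xi\Bigm|y\Bigr)\le1 .
\end{equation}

\emph{One observation has finite information.}
Put $L=L_0\cap\bigcap_j\bu^{\rho\n_j}M_{J_j}$. Then $y$ is a uniformly
random extension of $y|_L=(x+w_\infty)|_L$, where
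\[
 w_\infty=\tau gP_0\bg+\sum_jA_{-\rho\n_j}w^j_\infty .
\]
The spectral projections are bounded on $\Theta$, so the spectral density
of $w_\infty$ is at least a constant times $|g|^2$. Its $\log\det$ is
therefore integrable. Lifting $x(\bc)$ to $[0,1)^r$, we see that
$(x+w_\infty)(\bc)$ has finite information rate with $x$.

The module $L$ is bounded at every place, so
$q^ag\hat L\subset R_\Gamma^r$ for some $a$. Hence $L/(L\cap M_\tor)$ is
Noetherian over $R_\Gamma$, and $g'L\subset\sum R_\Gamma c_l$ for some
non-zero $g'\in R_\Gamma$. The module $L/(g'L+L\cap M_\tor)$ has finite
$\Gamma$-entropy, and $y=x$ on $L\cap M_\tor$. By~\eqref{fibre}
and~\eqref{negligible},
\[
 I(x;y\mid\Pi)<\infty .
\]

\emph{Successive observations.}
Let $w_0=w,w_1,w_2,\dots$ be independent copies of $w$, and put
$y_i=x+\alpha^{-iN\m}w_i$. These are conditionally independent given $x$.
By the second inequality in~\eqref{vertices} and the chain rule,
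\[
 aNh_\mu(\alpha_\Lambda,\xi)-a\le I(x;y_0,\dots,y_{a-1}\mid\Pi)
 \le I(x;y\mid\Pi)+aI(x;y_1\mid y,\Pi)
\]
for all $a\ge1$. Here we used that conditioning on $\Pi$ does not change
$\Lambda$-entropy. Thus
$Nh_\mu(\alpha_\Lambda,\xi)\le1+I(x;y_1\mid y,\Pi)$.

Use the components of $w_1$ as the independent copies in the increments.
The point $y_1$ is a uniformly random extension of
$(x+T^{-N}\tilde w_\infty)|_{t^NL}$. On $t^NL$ we have
\[
 y-y_1=T^{-N}(T^Nw_\infty-\tilde w_\infty)+\sum_j\alpha^{-\rho\n_j}w^j_{\mathrm f},
\]
which is determined by $o^0,\dots,o^s$. Each increment is conditionally
independent of $x$, $y$ and the other increments, given its own noise. So
the chain rule gives
\[
 I(x;y_1\mid y,\Pi)\le I(\bg;o^0)+\sum_{j=1}^sI(w^j_\infty,w^j_{\mathrm f};o^j\mid y,\Pi).
\]
Apply~\eqref{junk} and~\eqref{vertices}, and take the supremum over $\xi$.
\end{proof}

\section{Random sets of characters}\label{random}

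The filters of Section~\ref{rigidity} work only at a random set of
coordinates of positive density. Here we show that such a set is enough. In
this section assume the following.
\begin{enumerate}
\item[(E)] A function in $L^2(\mu)$ whose $\zd$-spectral measure is carried
by $Z(M)$ is either zero almost everywhere or non-zero almost everywhere.
\end{enumerate}
The first part of the next proof is a version, for a finite trace, of
Furstenberg's argument for the Borel density theorem~\cite{fu2}.

\begin{lemma}\label{span}
Let $\mu(S)>0$ and $b\in M$. For almost every $x$, the closed span of
$\{\widehat{\bu^\n b}\mid\alpha^\n x\in S\}$ in $L^2(\Theta;\CC^r)$
contains $\widehat{\bu^\n b}$ for every $\n\in\zd$.
\end{lemma}

\begin{proof}
Let $\mathcal M$ be the set of modes over $\Theta$. Let $P_x$ be the
orthogonal projection of $L^2(\mathcal M)$ onto the closed span
$\mathcal N_x$ of $\{z^\n\mid\alpha^\n x\in S\}$, so that
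$\mathcal N_{\alpha^\n x}=z^{-\n}\mathcal N_x$. We first show that $P_x=1$.

Split $\mathcal M$ into sets $Y_1,\dots,Y_r$ that inject into $\Theta$. The
functions $z^\gamma1_{Y_j}$ with $\gamma\in\Gamma$ form a Parseval frame.
Hence
\[
 \operatorname{tr}B=\sum_j\EE\langle B_x1_{Y_j},1_{Y_j}\rangle
\]
is a faithful trace on the algebra of bounded random operators satisfying
$B_{\alpha^\gamma x}=z^{-\gamma}B_xz^\gamma$ for $\gamma\in\Gamma$.

Fix $\n$ and write $z^{-\n}=\omega e^A$, with $|\omega|=1$ and $A$ real and
bounded. Let $P^s$ be the projection onto $e^{sA}\mathcal N_x$. Its
derivative in $s$ is $B_s+B_s^*$, where $B_s=(1-P^s)AP^s$. Therefore
\[
 \tfrac{d}{ds}\operatorname{tr}(AP^s)=2\operatorname{tr}(B_s^*B_s)\ge0 .
\]
As $P_{\alpha^\n x}=\omega P^1_x\bar\omega$, invariance of $\mu$ gives
$\operatorname{tr}(AP^1)=\operatorname{tr}(AP^0)$. So $B_0=0$, the
projection $P_x$ commutes with $A$, and
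$P_{\alpha^\n x}=z^{-\n}P_xz^\n$.

Put $\Phi(x,z)=(P_x1)(z)$. If $g=\sum g_\n\bu^\n$ kills $M$, then
\[
 \sum_\n g_\n z^\n\Phi(\alpha^\n x,z)=(P_xg)(z)=0 .
\]
So for almost every $z$ the spectral measure of $\Phi(\cdot,z)$ is carried
by $\{\zeta\mid z\zeta\in V\}$. For fixed $\zeta\notin Z(M)$ the variety
$V\cap\zeta^{-1}V$ has dimension less than $k-1$, so it contains only a
null set of modes. Apply Fubini's theorem to the product of the maximal
spectral type and the measure on $\mathcal M$. It shows that
$\Phi(\cdot,z)$ has spectrum in $Z(M)$ for almost every $z$. The same then
holds for
\[
 \|(1-P_x)1\|^2=\int_{\mathcal M}(1-\Phi(x,z))\,dz .
\]
This function vanishes on $S$, so by (E) it vanishes almost everywhere.
Hence $\mathcal N_x$ contains every $z^\n$, and $P_x=1$.

We now prove the lemma modulo the closed span of $\hat M_0$, for any
submodule $M_0\subset M$, by induction on the dimension of
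$U_0=\KK\otimes\bigl((R_db+M_0)/M_0\bigr)$. This closed span consists of
all $L^2$ sections of the spaces spanned by $\hat M_0(\theta)$.

Suppose that $\zd$ acts semisimply on $U_0$. For a Laurent polynomial $g$,
the vector $\widehat{gb}(\theta)$ is then congruent to $\sum_zg(z)b_z$ for
almost every $\theta$, where the $b_z$ are the spectral components of
$\hat b(\theta)$. These components are bounded, so the claim follows from
$P_x=1$.

Otherwise the minimal polynomial $\varphi$ over $\KK$ of some $s=\bu^\n$ on
$U_0$ has a repeated root. In that case $\Gamma'=\Gamma+\ZZ\n$ has rank
$k$. For $\mathbf l$ in a cube of side $a$ in $\Gamma'$, the elements
$\bu^{\mathbf l}b$ span a $\QQ$-subspace of $U_0$ of dimension
$O(a^{k-1})$. The expected number of these $\mathbf l$ with
$\alpha^{\mathbf l}x\in S$ is $\mu(S)a^k$. So there is a non-zero
$g\in R_{\Gamma'}$, divisible by $\varphi$ in $\KK[s^{\pm1}]$, for which
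\[
 S'=\bigcap_{\mathbf l\in\operatorname{supp}g}\alpha^{-\mathbf l}S
\]
has positive measure. Apply $s\,\partial/\partial s$ repeatedly to $g$, and
let $g'$ be the first result not divisible by $\varphi$. Its support lies
in that of $g$, and it vanishes at the repeated root. So $g'$ is neither
zero nor invertible on $U_0$. The inductive hypothesis applies to the
triples $(g'b,M_0,S')$ and $(b,M_0+R_dg'b,S)$, and together these give the
claim for $(b,M_0,S)$.
\end{proof}

If $g$ is a non-zero integer, or $g=\bu^\n-1$ with $\n\ne0$, then $g$ is
not a zero divisor on $M$, so $\dim M/gM<k$. By~\eqref{fibre},
\begin{equation}\label{multiply}
 h_\Lambda(g\Delta\mid\mathcal F)=h_\Lambda(\Delta\mid\mathcal F)
\end{equation}
for every $\Lambda$-process $\Delta$ in $X$ and every invariant
$\sigma$-algebra $\mathcal F$. This is the point at which mixing enters the
proof of Theorem~\ref{main}.

\begin{lemma}\label{small}
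Let $a_1,\dots,a_s$ generate $M$. Let $S_1,\dots,S_s$ be sets of positive
$\mu$-measure in an invariant $\sigma$-algebra $\mathcal F$. Let $\Delta_i$
be $\Lambda$-processes in $X$, jointly stationary with $x$, such that
\[
 1_{S_j}(\alpha^\n x)\,\|\Delta_i(\bu^\n a_j)\|\to0\quad\mbox{in probability}
\]
for all $\n\in\zd$ and all $j$. Then
$h_\Lambda(\Delta_i\mid\mathcal F)\to0$.
\end{lemma}

\begin{proof}
Fix $\epsilon>0$. The constants $C$ below depend only on $q$ and $T$. For
$E\subset\zd$, let $G_E(x)$ be the group generated by the elements
$\bu^\n a_j$ with $\n\in E$ and $\alpha^\n x\in S_j$. For a cube
$F\subset\Gamma$, let $L_F$ be the free abelian group on the
$\bu^\gamma c_l$ with $\gamma\in F$.

Take $|\Theta|>1-\epsilon$. By Lemma~\ref{span} there is a finite $E$ such
that the projection of each $\hat c_l$ on the span of
$\hat G_E(x)1_\Theta$ has expected squared norm greater than $1-\epsilon$.
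The vectors $\widehat{\bu^\gamma c_l}$ are orthonormal in
$L^2(\widehat\Gamma;\CC^r)$, so Bessel's inequality gives
\[
 \EE\operatorname{rank}G_{E+F}(x)\ge(1-\epsilon)r|F| .
\]
One non-zero element of $R_\Gamma$ multiplies all $\bu^\n a_j$ with
$\n\in E$ into $\sum R_\Gamma c_l$. So $G_{E+F}(x)+L_F$ has rank at most
$r|F|+o(|F|)$. Fix $F$ large. Then $L_F\cap G_{E+F}(x)$ has expected corank
at most $2r\epsilon|F|$ in $L_F$.

Let $Y_x$ be the identity component of the annihilator of this intersection
in $\widehat{L_F}=\TT^{rF}$. It is $\mathcal F$-measurable, and only
finitely many annihilators occur. By~\eqref{multiply} we may multiply all
the $\Delta_i$ by one integer, and so assume that the distance from
$\Delta_i|_{L_F}$ to $Y_x$ tends to $0$ in probability.

We now encode the layers
$\Delta^j=(\Delta_i(t^j\bu^\gamma\bc))_{\gamma\in\Gamma}$, one after the
other, to a small precision $\eta$ in the supremum norm. Tile $\Gamma$ by
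translates of $F$. Since $q\Delta^{j+1}=(qT)\Delta^j$, the code for layer
$j$ confines $q\Delta^{j+1}$ on each tile to a ball of radius $C\eta$. The
preimage of this ball under multiplication by $q$ is covered by $C^{|F|}$
balls of radius $\eta$. If $\eta$ is small in terms of the finitely many
tori $Y$ that occur, the part of the preimage within $\eta/2$ of $Y$ is
covered by $C^{\dim Y}$ such balls. Indeed, two points of $Y$ whose
multiples by $q$ are $C\eta$-close differ by one of the $q^{\dim Y}$ points
of order dividing $q$, plus a tangent vector of length at most $C\eta$.

Let $\delta_i\to0$ be the probability that a tile is farther than $\eta/2$
from its torus. Given $\mathcal F$, the entropy of the code on a large cube
of $\Lambda$ is at most
\[
 C\epsilon+C\delta_i+H(\delta_i,1-\delta_i)
\]
per site. Tiles at the boundary of the cube are coded directly and do not
affect this bound.

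It remains to bound the entropy below the scale $\eta$, for which we follow
\cite[Sect.~3]{bh}. Let $s_B(\eta)$ be the largest size of a subset of
$X_{M'}$ that is $\eta$-separated in the coordinates $\bu^\n c_l$, $\n\in B$.
For $\eta'<\eta$, the sum of a $3\eta$-separated set and an
$\eta'$-separated set of diameter $2\eta$ is $\eta'$-separated. So the
latter set has at most $s_B(\eta')/s_B(3\eta)$ points. The topological
entropy of $X_{M'}$ is finite. Hence, if $\eta$ is small, this ratio is at
most $e^{\epsilon|B|}$ for every $\eta'$ and all large cubes $B$. Therefore
$\limsup_ih_\Lambda(\Delta_i|_{M'}\mid\mathcal F)\le C\epsilon$. Now
use~\eqref{fibre} and~\eqref{negligible}.
\end{proof}

\section{Measure rigidity in every entropy rank}\label{rigidity}

In the three lemmas of this section, assume (E), and assume that $M$ has
generators $a_1,\dots,a_s$ with $\widehat\mu(a_j)\ne0$. Fix $\epsilon$, $N$
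and $\Theta$ as in Section~\ref{redstep}.

\subsection{Narrow sectors}

\begin{lemma}\label{narrow}
There is a $\delta>0$ with the following property. Let $J_1,J_2,\dots$ be
finitely many disjoint sectors, with $|\mathcal M_{J_j}|\le\delta$, that
contain no slope of an unstable place. Then there are noises $w^j$ in $J_j$
with $\sum_j\mathsf c(w^j)\le1$.
\end{lemma}

\begin{proof}
Let $\Theta_j=\{\theta\mid P_{J_j}(\theta)\ne0\}$. Then
$|\Theta_j|\le\delta$, and each $\theta$ lies in at most $r$ of these sets.
Sectors with $|\Theta_j|=0$ have no cost, and we discard them. In
particular we may assume $k\ge2$. Put
\[
 v^j=P_{J_j}\bg,\qquad\lambda_j=\eta|\Theta_j|^{-1/2},\qquad w^j=\lambda_jv^j,
\]
with $\eta>0$ to be chosen. The increment of $w^j$ is a function of
$T^Nv^j-\tilde\bg$. By~\eqref{gauss},
$\mathsf c(w^j)\le\frac12\EE|T^Nv^j-v'|^2$ for every vector $v'$ measurable
with respect to $(x+w^j,\Pi)$. The coordinates of $T^Nv^j$ are the
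$v^j(t^Nc_l)$. It is therefore enough, for fixed $b\in M$, to estimate the
$v^j(b)$ with an arbitrarily small sum of mean square errors.

Let $\Psi_a=\EE(\chi_a\mid\Pi)$. Each $\Psi_{a_j}$ has non-zero mean. Apply
Lemma~\ref{span} to the sets $\{\Psi_{a_j}\ne0\}$. Given $\epsilon'>0$, it
provides bounded $\Pi$-measurable functions $\beta_a$, indexed by finitely
many $a\in M$, with
\[
 \EE\Bigl\|\hat b-\sum_a\beta_a\Psi_a\hat a\Bigr\|^2_{L^2(\Theta;\CC^r)}\le\epsilon' .
\]
The constants $C$ below depend on this choice, but not on $\eta$ or on the
sectors. By Taylor's formula,
\begin{multline*}
 \frac1{2\pi i\lambda_j}\sum_a\beta_a(x)\chi_a(x+w^j)-v^j(b)
 =\frac1{2\pi i\lambda_j}\sum_a\beta_a\chi_a\\
 +\Bigl(\sum_a\beta_a\Psi_av^j(a)-v^j(b)\Bigr)
 +\sum_a\beta_a(\chi_a-\Psi_a)v^j(a)+e_j,
\end{multline*}
where $\EE|e_j|^2\le C\lambda_j^2|\Theta_j|^2=C\eta^2|\Theta_j|$. Apply the
multiplier $1_{\Theta_j}$ to both sides. It fixes $v^j(b)$, and it turns
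the first term on the left into a function of $(x+w^j,\Pi)$. The real part
of that function is our estimate. We bound the sum over $j$ of the squared
norm of each of the four terms on the right.

The first term contributes at most $Cr\delta/\eta^2$, because
$\lambda_j^{-2}\le\delta/\eta^2$ and $\sum_j1_{\Theta_j}\le r$. The second
contributes at most $r\epsilon'$, because $\bg$ is independent of $x$. The
fourth contributes at most $Cr\eta^2$.

In the third term, $\beta_a(\chi_a-\Psi_a)$ is orthogonal to $L^2(\Pi)$, so
its spectral measure $\varsigma_a$ on $\widehat\Gamma$ is absolutely
continuous. The spectral measure of its product with $v^j(a)$ is the
convolution of $\varsigma_a$ with a density bounded by $C1_{\Theta_j}$. So
this term contributes at most
\[
 C\sum_{a,j}\int_{\Theta_j}\varsigma_a(\theta^{-1}\Theta_j)\,d\theta
 \le Cr\sum_a\sup_{|Y|\le\delta}\varsigma_a(Y),
\]
which tends to $0$ with $\delta$. Choose $\epsilon'$, then $\eta$, then
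$\delta$.
\end{proof}

\subsection{Atomic slopes}
At an atomic slope the band cannot be narrowed, and we use recurrence
instead. No ergodicity is available along the isometric direction;
identity~\eqref{multiply} takes its place.

\begin{lemma}\label{rigid}
Let $w$ be a $\Gamma$-process in $X$, independent of $x$. Assume that
$\alpha^{\n_i}w\to w$ in probability for some $\n_i\to\infty$ in $\zd$, and
that $\EE\|w(t^{-j}b)\|$ decays exponentially as $j\to\infty$ for each
$b\in M$. Then $h_\Gamma(x\mid x+w)=0$.
\end{lemma}

\begin{proof}
Consider all weak limits of the operators $\phi\mapsto\phi\circ\alpha^{\n_i}$
on $L^2(\mu)$, along all sequences $\n_i\to\infty$ with
$\alpha^{\n_i}w\to w$. They form a non-empty weakly compact set. This set
is a semigroup, because $\alpha^{\n+\n_i}w\to\alpha^\n w$ for each fixed
$\n$. By the Ellis--Numakura lemma it contains an idempotent $Q$. Replace
$(\n_i)$ by a sequence that gives $Q$, and put $\Psi_a=Q\chi_a$. Then
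\[
 \Psi_{\bu^\n a}=\Psi_a\circ\alpha^\n,\qquad\EE\Psi_a=\widehat\mu(a),\qquad
 \Psi_a\circ\alpha^{\n_i}\to\Psi_a\mbox{ in }L^2(\mu).
\]
The last convergence holds weakly because $Q^2=Q$, and hence in norm.

Let $y=x+w$. The functions $\chi_a(\alpha^{\n_i}y)$ converge weakly to
$\Psi_a(x)\chi_a(w)$. Dividing by $\chi_a(y)$ shows that
$\Psi_a(x)\overline{\chi_a(x)}$ is a function of $y$. Let $\mathcal F$ be
the $\zd$-invariant $\sigma$-algebra generated by the functions
$\Psi_a\overline{\chi_a}$ for $a\in M$. It is thus determined by $y$, and
it contains the sets $\{\Psi_a\ne0\}$.

Let $x'$ be a conditionally independent copy of $x$ over $\mathcal F$, and
put $\Delta=x-x'$. On $\{\Psi_a\ne0\}$ we have
$\chi_a(\Delta)=\Psi_a(x)/\Psi_a(x')$. So for
$\Delta_i=(\bu^{\n_i}-1)\Delta$, the coordinate $\Delta_i(a)$ tends to $0$
in probability on $\{\Psi_a\ne0\}$. Lemma~\ref{small} applies with
$S_j=\{\Psi_{a_j}\ne0\}$. Together with~\eqref{multiply} it gives
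\[
 h_\Lambda(x\mid\mathcal F)=h_\Lambda(\Delta\mid x')
 \le h_\Lambda(\Delta\mid\mathcal F)=h_\Lambda(\Delta_i\mid\mathcal F)\to0 .
\]

Let $\xi$ be a partition obtained by cutting finitely many coordinates
$x(b)$ at points whose $\eta$-neighbourhoods have measure $O(\eta)$.
Lebesgue almost every point has this property, so such partitions generate.
Put $\xi_j=\xi(\alpha^{-j\m}x)$. By the decay assumption, $H(\xi_j\mid y)$
is summable over $j\ge0$. For every $a\ge1$,
\[
 h_\Gamma(\xi_0\mid y)
 \le\sum_{j\ge a}H(\xi_j\mid y)+h_\Gamma\bigl(\xi_0\bigm|(\xi_j)_{j\ge a},\mathcal F\bigr).
\]
The last term is at most $a\,h_\Lambda(\xi\mid\mathcal F)=0$. Let
$a\to\infty$.
\end{proof}

\begin{lemma}\label{point}
If $\sigma$ is atomic, the sector $J=\{\sigma\}$ has noises of arbitrarily
small cost.
\end{lemma}

\begin{proof}
Take $\be$, $s_i$ and $\n_i$ from Lemma~\ref{atomic}. On each $E_z$ write
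$A_\n=z^\n\exp B_\n$, where $B_\n$ is nilpotent and linear in $\n$, and put
$B=B_\be$. Inside the range of $P_J$, let $P^{(l)}$ be the orthogonal
projection onto $\ker B^{l+1}\ominus\ker B^l$ for $0\le l<r$. Define
\[
 v=P_J\bg,\qquad D_i=\sum_ls_i^{-l}P^{(l)},\qquad w^{(i)}=D_iv+w_{\mathrm f}.
\]
By Lemma~\ref{atomic}, for each integer $0\le a\le r$,
\[
 \alpha^{a\n_i}w^{(i)}\longrightarrow
 w^{[a]}=w_{\mathrm f}+\sum_l\frac{a^l}{l!}B^lP^{(l)}v
\]
in probability. The real part of $w^{[a]}$ lies in $\ker B$, so
$\alpha^{\n_i}w^{[a]}\to w^{[a]}$. This real part is contracted
exponentially by $T^{-1}$, and $w_{\mathrm f}(t^{-j}b)=0$ for large $j$. So
Lemma~\ref{rigid} gives $h_\Gamma(w^{[a]}\mid x+w^{[a]})=0$. By~\eqref{usc}
and the invariance of $\mu$,
\begin{equation}\label{decode}
 h_\Gamma(\xi\mid x+w^{(i)})=h_\Gamma(\xi\mid x+\alpha^{a\n_i}w^{(i)})\to0
\end{equation}
for every finite $w^{[a]}$-measurable partition $\xi$.

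The point $w^{[a]}\in X$ determines its real part. To see this, lift
$w^{[a]}(t^{-j}\bc)$ to $(-\frac12,\frac12]^r$ and apply $T^j$. By Gaussian
tail bounds the result converges to the real part in $L^2$ as $j\to\infty$.
Varying $a$ now determines each $B^lP^{(l)}v$, and hence $v$ and
$w_{\mathrm f}$. So $h_\Gamma(\xi\mid x+w^{(i)})\to0$ for every finite
$(v,w_{\mathrm f})$-measurable partition $\xi$.

The first component of the increment of $w^{(i)}$ is a function of
$T_iv-\tilde\bg$, where $T_i=D_i^{-1}T^ND_i$ on the range of $P_J$. The
multipliers $T_i$ are uniformly bounded, because $T$ preserves each
$\ker B^l$. Conditioning on $\xi$ and using~\eqref{gauss}, we obtain
\[
 \mathsf c(w^{(i)})\le h_\Gamma(\xi\mid x+w^{(i)})
 +h_\Gamma\bigl(w_{\mathrm f}|_{t^NM_J}\bigm|\xi\bigr)
 +C\,\EE\bigl|v-\EE(v\mid\xi)\bigr|^2 .
\]
The process $w_{\mathrm f}|_{t^NM_J}$ has finite entropy, so the last two
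terms are small when $\xi$ is fine enough. Then let $i\to\infty$.
\end{proof}

\subsection{The rigidity theorem}

\begin{theorem}\label{main}
Let $\mathsf X_M$ be a mixing algebraic $\zd$-action on a connected group,
with $M$ Noetherian and $\dim M\le k<d$. Let $\mu$ be an invariant measure,
and assume that either
\begin{enumerate}
\item[(a)] $\mu$ is ergodic for every subgroup of rank $d-k+1$, or
\item[(b)] $Z(M)$ is finite and $\mu$ is ergodic for $q_0\zd$.
\end{enumerate}
Then every subgroup of rank $k$ acts on $(X_M/G_\mu,\mu)$ with zero
entropy.
\end{theorem}

\begin{proof}
We first check (E). In case (a), a function with spectrum in one of the
cosets making up $Z(M)$ is an eigenfunction for a subgroup of rank at least
$d-k+1$. That subgroup is ergodic, so the eigenspace is at most
one-dimensional and consists of eigenfunctions for $\zd$. Moreover no
non-trivial eigenvalue has finite order. In case (b), no non-trivial
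element of finite order in the group generated by $Z(M)$ is an eigenvalue.
So in both cases a function with spectrum in $Z(M)$ is a finite sum of
eigenfunctions whose eigenvalues generate a torsion-free group. It is
therefore a trigonometric polynomial on a factor that is a connected torus
with Haar measure, and (E) follows.

The annihilator of $G_\mu$ is the submodule $M_0$ generated by the elements
$a$ with $\widehat\mu(a)\ne0$. It is Noetherian, and $Z(M_0)\subset Z(M)$.
Replacing $M$ by $M_0$ puts us in the setting of this section, and we must
show that $h_\mu(\alpha_\Lambda)=0$.

Fix $\epsilon$, $N$ and $\Theta$, and take $\delta$ from
Lemma~\ref{narrow}. Push the measure on unstable modes forward to the line
of slopes. Use as one-point sectors the slopes of the unstable places and
the finitely many atoms of mass greater than $\delta/2$. Cover all but
$\epsilon$ of the remaining mass by finitely many further disjoint sectors
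of mass at most $\delta$. By Lemmas~\ref{narrow} and~\ref{point}, these
sectors have noises of total cost at most $2$. Theorem~\ref{reduction}
gives
\[
 h_\mu(\alpha_\Lambda)\le C\epsilon+\frac{C\log N+2}N .
\]
Let $N\to\infty$ and $\epsilon\to0$.
\end{proof}

Suppose that $Z(M)$ is finite. The corresponding set for the subaction of
$q_0\zd$ consists of the $q_0$-th powers of the elements of $Z(M)$, and so
generates a torsion-free group. Hence Theorem~\ref{main} applies, for this
subaction, to the $q_0\zd$-ergodic components of any invariant measure.

\section{Applications to disjointness}\label{apps}

Let $\p\subset R_d$ be a prime ideal with $\p\cap\ZZ=0$. Write
$\dim\p=\dim R_d/\p$ and
\[
 K(\p)=\{\n\in\zd\mid\bu^{a\n}-1\in\p\mbox{ for some }a\ge1\}.
\]
Call $\p$ \emph{flexible} if $\dim\p\ge d-\operatorname{rank}K(\p)$. Two
such primes are \emph{commensurable} if they have the same intersection
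with $R_\Lambda$ for some $\Lambda$ of finite index. They are
\emph{related} if they are commensurable, or if both are flexible with the
same group $K$. This is an equivalence relation. For mixing actions,
flexible simply means of positive entropy.

\begin{theorem}\label{disjoint}
Let $\mathsf X_1,\dots,\mathsf X_n$ be algebraic $\zd$-actions on compact
connected abelian metrizable groups, with dual modules $M_1,\dots,M_n$. The
following are equivalent.
\begin{enumerate}
\item The systems are mutually disjoint.
\item The systems are pairwise disjoint.
\item No two of them have a non-trivial common measurable factor after
restriction to a subgroup of finite index.
\item For $i\ne j$, no associated prime of $M_i$ is related to an
associated prime of $M_j$.
\end{enumerate}
\end{theorem}

\begin{proof}
Suppose that (4) fails for primes $\p$ and $\p'$. If they are
commensurable, then $R_\Lambda/(\p\cap R_\Lambda)$ embeds in both modules
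for some $\Lambda$ of finite index. If both are flexible with the same $K$,
then for some $a\ge1$ the group $a\zd$ acts on both prime systems through
$a\zd/aK$. Either this quotient is trivial, or both of its actions are
mixing with positive entropy and so share a Bernoulli factor~\cite{ow}. In
every case two of the systems have a common non-atomic factor for a
subaction of finite index, so (3) fails. The relatively independent joining
over that factor is singular to the product measure. So is the average of
its finitely many images under $\zd$, and (2) fails.

Clearly (1) implies (2), and (4) passes to subactions of finite index. So
it remains to deduce (1) from (4).

A joining is determined by its Fourier coefficients, so we may always
replace the modules by finitely generated submodules. By primary
decomposition, each $M_i$ then embeds in a finite direct sum of modules
with one associated prime each, with no new primes appearing. Joinings lift
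to the corresponding extensions. After grouping the summands, it is enough
to treat the case in which the associated primes of each $M_i$ lie in a
single class, the $n$ classes being distinct.

We argue by induction on $n\ge2$. Say that the family \emph{splits} if it
is a union of two non-empty subfamilies such that some subgroup acts with
completely positive entropy on each member of the first, and with zero
entropy on each member of the second. In that case we are done: by
induction a joining is the product measure on each subfamily, and these two
products are disjoint. Assume from now on that the family does not split.

If $\n$ lies in some but not all of the groups $K$, then $\ZZ\n$ splits the
family. So all these groups equal one group $K$, and $K\ne\zd$ because
there is more than one class. Restrict to a complement of $K$ in $\zd$. The
classes remain distinct and the actions become mixing. A flexible class
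would now split off, using the whole acting group, so there is none. After
passing to a subgroup of finite index, each $M_i$ has one associated prime
$\p_i$, with $\dim\p_i<d$.

For a generic subgroup $\Lambda$ of rank $l$, the prime $\p\cap R_\Lambda$
has dimension $\min(\dim\p,l+1)$. This is seen by projecting a tangent
space of $\log V(\p)$. So $\Lambda$ acts on $X_i$ with completely positive
entropy if $\dim\p_i\ge l$, and with zero entropy otherwise. Hence all the
$\p_i$ have the same dimension $k$.

Let $H_i$ be the largest subtorus of $(\CC^*)^d$ that preserves $V(\p_i)$.
Say that $H_1$ has the largest dimension $j$, and let
$\Lambda_0\subset\zd$ be its annihilator, which has rank $d-j$. The prime
$\p_i\cap R_{\Lambda_0}$ has dimension at least $k-j$, with equality
exactly when $H_i=H_1$. If the $H_i$ were not all equal, a generic subgroup
of $\Lambda_0$ of rank $k-j+1$ would split the family. So they are equal,
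and each $V(\p_i)$ is the full preimage of its image in
$\operatorname{Hom}(\Lambda_0,\CC^*)$. The primes
$\p_i\cap R_{\Lambda_0}$ are thus pairwise incommensurable, of dimension
$k-j<d-j$. Restricting to $\Lambda_0$, we may assume that every $H_i$ is
trivial.

Now $M=\bigoplus M_i$ has $Z(M)$ finite. The $q_0\zd$-ergodic components of
a joining are joinings for that subaction. So we may pass to the subaction
and assume that Theorem~\ref{main} applies to our joining $\mu$. Let $M_0$
be the annihilator of $G_\mu$. If $M_0\ne0$, it contains an element whose
annihilator is one of the $\p_i$. These primes are distinct and have the
same dimension, so the element lies in $M_i$. The dual of $M_0\cap M_i$ is
then a non-trivial factor of $X_M/G_\mu$ carrying Haar measure. A generic
subgroup of rank $k$ acts on it with positive entropy, contrary to
Theorem~\ref{main}. Hence $M_0=0$, and $\mu$ is Haar measure.
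\end{proof}

Finally we describe measurable factors. For $k=1$ the next result is due to
Einsiedler and Lindenstrauss~\cite{el}. The passage from self-joinings to
factors goes back to Veech~\cite{veech}.

\begin{theorem}\label{factors}
Let $\mathsf X_M$ be a mixing algebraic $\zd$-action on a connected group
$X$. Assume that $M$ is Noetherian, that all its associated primes have the
same dimension $k<d$, and that $Z(M)$ is finite. Then every invariant
$\sigma$-algebra $\mathcal A$ coincides, modulo Haar measure, with the
$\sigma$-algebra of $\Phi$-invariant subsets of $X/Y$, for some closed
invariant subgroup $Y$ and some finite group $\Phi$ of affine automorphisms
of $X/Y$.
\end{theorem}

\begin{proof}
Let $Y$ be the group of translations that fix every set in $\mathcal A$.
Passing to $X/Y$, we may assume $Y=0$. Let $\Phi$ be the group of affine
automorphisms that fix every set in $\mathcal A$ and whose linear parts
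commute with the subaction of $q_0\zd$. An element of $\Phi$ is determined
by its linear part, so $\Phi$ is countable.

Let $\mu$ be a typical $q_0\zd$-ergodic component of the relatively
independent self-joining over $\mathcal A$. A generic subgroup of rank $k$
acts with completely positive entropy on $X$. By Theorem~\ref{main} it acts
with zero entropy on $(X\times X)/G_\mu$, so this quotient is independent
of each coordinate. Thus $\mu$ is an average of Haar measures on cosets of
$G_\mu$, each of which has Haar marginals and identifies the two copies of
$\mathcal A$. It follows that $G_\mu$ projects onto both factors, and that
its intersection with each factor lies in $Y=0$. So each of these cosets is
the graph of an element of $\Phi$.

Therefore $\EE(\psi\mid\mathcal A)=\sum_{\phi\in\Phi}p_\phi\,\psi\circ\phi$
for all $\psi\in L^2(X)$, where $p$ is a probability vector. As $X$ is
connected, distinct affine maps give mutually singular graph measures, so
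$p$ is unique. Composing with an element of $\Phi$ does not change the
left-hand side, so $p$ is constant. Hence $\Phi$ is finite, and
$\mathcal A$ consists of the $\Phi$-invariant sets.
\end{proof}

\end{document}
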